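\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{thmproducts}{Theorem \ref{products}}
\newtheorem*{thmsimply}{Theorem \ref{simply}}
\newtheorem*{thmbundles}{Theorem \ref{bundles}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{Taut foliations on circle bundles and the genus of compact leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact leaf of a taut foliation on a closed four-manifold need not minimise genus in its homology class, which answers a question of Kronheimer in the negative. There are counterexamples with leaves of arbitrarily large genus on the four-torus and on simply connected manifolds. We also show that every oriented circle bundle over a closed, oriented three-manifold carries a taut foliation. The main tool is a sum of foliations along $S^2\times S^1$ that removes compact leaves.
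\end{abstract}

\maketitle

\section{Introduction}
An oriented foliation $\F$ by surfaces is \emph{taut} if some closed 2-form is positive on its leaves. In dimension three, Thurston \cite{Th2} proved that the Euler class of a taut foliation bounds the genus of embedded surfaces, and hence that compact leaves minimise genus. Kronheimer \cite{Kro2} showed that such bounds persist in $S^1\times M^3$, and he raised the question of whether taut foliations give genus bounds on 4-manifolds in general \cite{Kro1}. The expected answer is known as Kronheimer's conjecture (cf. \cite{Sco}).

\begin{conj}[Kronheimer]\label{conj}
Let $\F$ be a taut foliation of a closed, oriented 4-manifold, with tangent bundle $T\F$ and normal bundle $N\F$. Then every embedded, oriented surface $S$ without sphere components satisfies
\[ \chi(S)+S\cdot S\leq e(T\F)\cdot S+e(N\F)\cdot S. \]
In particular, if $S$ is homologous to a compact leaf $L$, then $\chi(S)\leq\chi(L)$.
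\end{conj}

The statement about compact leaves holds whenever $\F$ has a smooth invariant transverse area form. Adding a small multiple of the closed form in the definition then gives a symplectic form that is positive on the leaves, and the symplectic Thom conjecture \cite{OS} applies. Kronheimer's bounds for products have also been extended to most circle bundles over irreducible 3-manifolds by Friedl--Vidussi \cite{FV} and Nagel \cite{Nag}. Without tautness there is an $h$-principle \cite{Th1}, which Mitsumatsu and Vogt \cite{MV} used to realise surfaces as compact leaves, but it gives no control over tautness.

Our main result is that the statement about compact leaves is false, even on aspherical K\"ahler surfaces such as $T^4$. We write $\Sigma_k$ for the closed, oriented surface of genus $k$.

\begin{thmproducts}
For all $g>k\geq 0$ there is a smooth taut foliation of $\Sigma_k\times T^2$ with a compact leaf of genus $g$ that is homologous to $\Sigma_k\times pt$.
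\end{thmproducts}

The conjecture cannot be repaired by assuming simple connectivity either.

\begin{thmsimply}
For every $g\geq 2$ there is a closed, simply connected 4-manifold $X_g$ with a smooth taut foliation that has a compact leaf of genus $g$ homologous to an embedded sphere. The manifold $X_2$ is homeomorphic to $S^2\times S^2$.
\end{thmsimply}

The leaves of a taut foliation are minimal surfaces for some metric \cite{Su2}, so these are also counterexamples if one takes that weaker property as the definition of tautness. We are not aware of any earlier example of a compact leaf of a taut foliation that fails to minimise genus.

Our main tool resembles a step in Bowden's proof \cite{Bow} that the base of a symplectic circle bundle is prime. There a connected sum decomposition of the base splits the total space along $S^2\times S^1$, and in a finite cover this splitting contradicts Taubes' nonvanishing theorem. Here a similar splitting plays the opposite role. Foliations can be glued along $S^2\times S^1$, and doing so can destroy the null-homologous torus leaves that obstruct tautness. If the second summand is chosen well, the underlying manifold does not change. This gives a substitute for the Reeb component that is compatible with tautness (Theorem \ref{filling}). One consequence is that the foliated analogue of Bowden's theorem fails completely.

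\begin{thmbundles}
Every oriented circle bundle over a closed, oriented 3-manifold carries a smooth foliation by surfaces that has no nonzero invariant transverse measure. In particular, some exact 2-form is positive on its leaves.
\end{thmbundles}

\emph{Outline of paper.} In Section \ref{sums} we define the sum of two foliations along $S^2\times S^1$ and determine its invariant measures. In Section \ref{fill} we use it to foliate $T^2\times D^2$, and in Section \ref{circle} we deduce Theorem \ref{bundles}. Section \ref{leaves} treats surgeries on products of surfaces and contains the proof of Theorem \ref{products}. The simply connected examples are constructed in Section \ref{sc}.

\section{Sums along $S^2\times S^1$}\label{sums}
Except for local models, manifolds are smooth, compact, connected and oriented. Foliations of 4-manifolds are smooth, have oriented 2-dimensional leaves, and are transverse to the boundary. Two foliations that induce the same line field on a common boundary can be glued, using collars tangent to the leaves and reversing the leaf orientation of one of them if necessary.

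An \emph{invariant measure} is a holonomy invariant transverse measure that is finite on compact transversals. Its support is a closed union of leaves. On a closed manifold it defines a class in $H_2(X,\R)$ by integration along the leaves. We call a foliation \emph{dissipative} if its only invariant measure is zero. If a foliation is dissipative on a submanifold of codimension zero, then no leaf meeting that submanifold lies in the support of an invariant measure. We shall use the following criterion.

\begin{thm}[Sullivan \cite{Su1}, Theorems I.7 and I.13]\label{sullivan}
A foliation of a closed manifold is taut if and only if no nonzero invariant measure is null-homologous. If the foliation is dissipative, then some exact 2-form is positive on its leaves.
\end{thm}

The polynomial $x(x-1)^2-1$ is irreducible over $\mathbb{Q}$. It has one real root, which is greater than $1$, and two nonreal roots of modulus less than $1$. We fix one of the latter, call it $\kappa$, and choose $\lambda\in\C$ with $e^\lambda=\kappa$. The reason for this choice will appear in Example \ref{inoue}.

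\begin{defn}
A \emph{$\kappa$-loop} is an embedded loop in the interior of a leaf whose holonomy germ is smoothly conjugate to the map $z\mapsto\kappa z$ of $\C$.
\end{defn}

A foliation is determined near such a loop by its holonomy. Hence, after rescaling, a $\kappa$-loop $\gamma$ has arbitrarily small neighbourhoods isomorphic to
\[ N=S^1\times Q,\qquad Q=(-1,1)\times\{z\in\C : |z|<2\}, \]
with coordinates $(s,y,z)$, $s\in\R/\Z$, and with the foliation $dz=\lambda z\,ds$. Here $\gamma=\{y=0,\ z=0\}$. Replacing $y$ by $-y$ if necessary, we may assume that the isomorphism preserves the orientation of the leaves.

\begin{lem}\label{contraction}
Let $I\subset(-1,1)$ be an open interval. Every invariant measure on the part of $N$ where $y\in I$ is supported on the annulus $z=0$.
\end{lem}
\begin{proof}
The measure $\nu$ on a transverse disc is invariant under $z\mapsto\kappa z$. So for $r<2$ we have $\nu(|z|\leq r)=\nu(|z|\leq|\kappa|^nr)$ for all $n\geq0$, and the right hand side converges to $\nu(\{0\})$.
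\end{proof}

Consider the solid torus $V=\{y=0,\ |z|\leq1\}\subset N$. Let $\hat Q$ be the double cover of $Q$ branched along the circle $\{y=0,\ |z|=1\}$, so that $\hat N=S^1\times\hat Q$ is a double cover of $N$ branched along $\partial V$. Since $\operatorname{Re}\lambda\neq0$, the torus $\partial V$ is transverse to the foliation. Near it, the function $\zeta=\log|z|+iy$ and the two first integrals
\[ s-\frac{\log|z|}{\operatorname{Re}\lambda},\qquad \arg z-\frac{\operatorname{Im}\lambda}{\operatorname{Re}\lambda}\log|z| \]
are local coordinates on $N$. Replacing $\zeta$ by $\sqrt\zeta$ gives local coordinates on $\hat N$. Thus the foliation pulls back to a smooth, oriented, nonsingular foliation of $\hat N$. Over $N\setminus V$ the cover consists of two disjoint sheets.

Now let $(X_j,\F_j)$, $j=1,2$, be foliated manifolds with $\kappa$-loops $\gamma_j$, and identify a neighbourhood of each with $N$. Gluing $X_j\setminus V$ to $\hat N$ along the $j$-th sheet gives a foliated manifold, which we call the \emph{sum} of $X_1$ and $X_2$ along $\gamma_1$ and $\gamma_2$. Informally, one slits both manifolds open along $V$ and reglues them crosswise.

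Let $Q_0\subset Q$ be a closed convex ball whose interior contains the disc $\{y=0,\ |z|\leq1\}$. The branch circle is unknotted, so the preimage of $Q_0$ in $\hat Q$ is $S^2\times[0,1]$. As a smooth manifold the sum is therefore
\begin{equation}\label{split}
\bigl(X_1\setminus\operatorname{int}(S^1\times Q_0)\bigr)\ \cup_{S^2\times S^1}\ \bigl(X_2\setminus\operatorname{int}(S^1\times Q_0)\bigr).
\end{equation}

\begin{lem}\label{topology}
Let $X$ be the sum of $X_1$ and $X_2$ along $\gamma_1$ and $\gamma_2$.
\begin{enumerate}
\item If $X_2=S^1\times S^3$ and $\gamma_2$ generates its fundamental group, then there is a diffeomorphism $X\cong X_1$ that is the identity on $X_1\setminus N$.
\item If $\gamma_1$ is null-homotopic in $X_1$, then $X\cong X_1\# X_2'$, where $X_2'$ is obtained from $X_2$ by surgery on $\gamma_2$ with one of the two framings.
\end{enumerate}
\end{lem}
\begin{proof}
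Homotopic embedded loops in a 4-manifold are isotopic. In the first case the second piece of (\ref{split}) is therefore $S^1\times B^3$, and every diffeomorphism of $S^1\times S^2$ extends over it \cite{Glu}. In the second case $\gamma_1$ is isotopic to a standard circle in a ball, so the first piece is $X_1\#(D^2\times S^2)$.
\end{proof}

The next proposition shows that summing with a dissipative foliation creates no invariant measures, and destroys all those that pass near $\gamma_1$.

\begin{prop}\label{kill}
Suppose that $X_2$ is closed and $\F_2$ is dissipative. Then every invariant measure of the sum is supported in $X_1\setminus N$, and so is an invariant measure of $\F_1$ whose support misses $N$.
\end{prop}
\begin{proof}
Let $\nu$ be an invariant measure of the sum. The part of $\hat N$ where $y\neq0$ consists of two copies of each half $\{\pm y>0\}$ of $N$, and it meets every leaf of $\hat N$. By Lemma \ref{contraction}, the support of $\nu$ meets $\hat N$ only in the preimage of $\{z=0\}$. This preimage consists of two annuli, each joining one side of $\gamma_1$ to one side of $\gamma_2$.

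Suppose that one of these annuli lies in the support, and let $\hat L$ be its leaf. Then $\nu$ has an atom on $\hat L$. As $\nu$ is finite on compact transversals, $\hat L$ has only finitely many plaques in a finite cover by flow boxes, and so is compact.

Let $L$ be the leaf of $\F_2$ through $\gamma_2$, and let $L'$ be the component of $L\setminus\gamma_2$ that the annulus enters. We claim that $L'$ misses $V$. Otherwise follow a path in $L'$, starting on the annulus, until it first meets $V$. This path lifts to $\hat L$ and ends at a point of $\hat N$ with $z\neq0$, which is impossible since $\hat L$ lies in the support. Hence $L'$, completed by its boundary circles, is a closed subsurface of $\hat L$ and is compact.

If $L'$ abuts $\gamma_2$ on both sides, then $L$ is a compact leaf of $\F_2$, which carries an invariant measure. If it does so on one side only, then $\gamma_2$ is null-homologous in $L$. But the determinant of the linear holonomy defines a homomorphism $H_1(L)\to\R_{>0}$, whose value on $\gamma_2$ is $|\kappa|^2\neq1$. Both cases are impossible, so $\nu$ vanishes on $\hat N$.

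It follows that the restriction of $\nu$ to each $X_j\setminus V$ extends by zero to an invariant measure of $\F_j$. For $j=2$ this measure is zero by assumption.
\end{proof}

\section{Foliations of $T^2\times D^2$}\label{fill}
In this section we foliate $T^2\times D^2$ dissipatively with prescribed linear boundary values. We start from two classical examples. The first is the local model of a turbulent foliation of an elliptic surface (cf. \cite{Bru}).

\begin{ex}[Spiralling onto the core]\label{spiral}
Use coordinates $w\in\R^2/\Z^2$ and $u\in D^2\subset\C$. Consider the linear foliation of $\partial(T^2\times D^2)$ in the direction $(v_0,v_1)\in\R^2\times\R$, where $v_1$ is the component along $\arg u$, and assume that $v_0\neq0$. Choose any primitive $\gamma\in\Z^2$ that is not parallel to $v_0$, and define a real linear map $\ell:\R^2\to\C$ by
\[ \ell(v_0)=iv_1,\qquad \ell(\gamma)=\lambda. \]
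The equation $du=u\,\ell(dw)$ defines a foliation of $T^2\times D^2$ that is transverse to the boundary and induces the given foliation there. The core $T^2\times0$ is a leaf, and the linear circle in it with class $\gamma$ is a $\kappa$-loop.

Every leaf meets every neighbourhood of this loop. Indeed, moving along a leaf in the direction $\gamma$ makes $|u|$ as small as we like. Moving in the direction $v_0$ then brings $w$ to the circle without changing $|u|$.
\end{ex}

The core in this example is a compact leaf, and in our applications it may be null-homologous. The second example will allow us to remove it.

\begin{ex}[The Cappell--Shaneson mapping torus]\label{inoue}
The matrix
\[ A=\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix}\in SL(3,\Z) \]
has characteristic polynomial $x(x-1)^2-1$. Let $C$ be the mapping torus of $A:T^3\to T^3$, and let $\gamma_C$ be the section through the origin. The manifold $C$ is an Inoue surface \cite{Ino}. It is foliated by the surfaces tangent to the suspension flow and to the real eigenline of $A$. With a suitable orientation, $\gamma_C$ is a $\kappa$-loop.

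Since the characteristic polynomial is irreducible, the eigenline is dense in $T^3$, and so all leaves are dense in $C$. A nonzero invariant measure would thus have full support, contradicting Lemma \ref{contraction}. Hence this foliation is dissipative.
\end{ex}

Surgery on $\gamma_C$ gives the homotopy spheres of Cappell and Shaneson \cite{CS} associated with $A$. They are known to be standard.

\begin{thm}[Akbulut--Kirby \cite{AK}, Gompf \cite{Go1}; see also \cite{Akb}, \cite{Go2}]\label{standard}
For either framing, surgery on $\gamma_C\subset C$ gives a manifold diffeomorphic to $S^4$.
\end{thm}

By Lemma \ref{topology}, summing with $C$ along a null-homotopic $\kappa$-loop therefore does not change the manifold. To treat essential loops we need one more summand.

\begin{prop}\label{hopf}
There is a dissipative foliation of $S^1\times S^3$ with a $\kappa$-loop that generates the fundamental group.
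\end{prop}
\begin{proof}
Let $P$ be a sphere with four open discs removed, with boundary circles $\partial_1,\dots,\partial_4$, and let $(t,m)$ be coordinates on $T^2=\R^2/\Z^2$. We obtain $S^1\times S^3$ from $P\times T^2$ by attaching four copies of $T^2\times D^2$. For $j=2,3,4$ we attach the copy along $\partial_j\times T^2$ so that $\partial_j$ bounds a disc, and for $j=1$ so that the $m$-circle does. The coordinate $t$ extends to the projection onto the $S^1$ factor.

Choose simple closed curves $c,c'\subset P$ that meet in two points, such that $c$ separates $\partial_1,\partial_2$ from $\partial_3,\partial_4$, and $c'$ separates $\partial_1,\partial_3$ from $\partial_2,\partial_4$. Let $\eta$ be a closed 1-form on $P$ with periods $\frac12,\frac12,-\frac12,-\frac12$ on $\partial_1,\dots,\partial_4$, which is a constant multiple of the angle form on each of these circles. Its period on $c'$ is zero, so we may assume that it vanishes near $c'$. With a suitable orientation of $c$, the integral of $\eta$ over each of the two arcs of $c\setminus c'$ is $\frac12$.

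Foliate $P\times T^2$ by $dt=\eta$, $dm=0$. Let $\psi$ be a diffeomorphism of $T^2$ that equals $z\mapsto\kappa z$ near the origin, where $z=t+im$, and that is isotopic to the identity through diffeomorphisms supported in $|z|<\frac1{10}$. Cut along $c'\times T^2$ and reglue by $\operatorname{id}\times\psi$. The foliation is horizontal near $c'\times T^2$, so the result is again foliated, and the manifold is unchanged.

Starting at the appropriate point of $c\cap c'$, the holonomy along $c$ is now $\tau\circ\psi^{-1}\circ\tau\circ\psi$, where $\tau(z)=z+\frac12$. Since $\psi$ is the identity near $\frac12$, this is $z\mapsto\kappa z+1$ near the origin. So $c$ lifts to a $\kappa$-loop $\gamma_0$ that winds once in the $t$-direction, and hence generates $\pi_1(S^1\times S^3)$.

On $\partial_j\times T^2$ the foliation is linear with direction $\partial_j\pm\frac12\partial_t$. We extend it over the four copies of $T^2\times D^2$ by Example \ref{spiral}. For $j=2,3,4$ the vector $v_0$ is $\pm\frac12\partial_t$, and we take $\gamma$ to be the $m$-circle. For $j=1$ it is $\partial_1\pm\frac12\partial_t$, and we take $\gamma=\partial_1$. This gives four null-homotopic $\kappa$-loops $\gamma_1,\dots,\gamma_4$. Every leaf of $P\times T^2$ reaches the boundary, so every leaf of the resulting foliation meets each neighbourhood of $\gamma_1\cup\dots\cup\gamma_4$.

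Now sum with a copy of $(C,\gamma_C)$ along each of $\gamma_1,\dots,\gamma_4$. Four applications of Proposition \ref{kill} show that the result is dissipative. The loop $\gamma_C$ normally generates $\pi_1(C)$, so by van Kampen's theorem none of these sums changes the fundamental group. In particular the remaining $\gamma_j$, $j\geq1$, stay null-homotopic at each step, and $\gamma_0$ stays a generator. By Lemma \ref{topology} and Theorem \ref{standard} the manifold is still $S^1\times S^3$.
\end{proof}

We can now prove the result on which all our constructions rest.

\begin{thm}\label{filling}
Every linear foliation of $T^3=\partial(T^2\times D^2)$ by lines or circles is induced by a dissipative foliation of $T^2\times D^2$.
\end{thm}
\begin{proof}
Suppose first that $v_0\neq0$, in the notation of Example \ref{spiral}. Take the sum of that foliation with the one of Proposition \ref{hopf}, along $\gamma$ and the generating $\kappa$-loop. By Lemma \ref{topology} the sum is diffeomorphic to $T^2\times D^2$ relative to the boundary. It is dissipative by Proposition \ref{kill}, since every leaf in Example \ref{spiral} meets $N$.

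If $v_0=0$, remove two open discs from $D^2$ to obtain a pair of pants $P'$. Let $\eta$ be a closed 1-form on $P'$ that vanishes near $\partial D^2$ and is a nonzero constant multiple of the angle form on each inner boundary circle. Foliate $T^2\times P'$ by $dw_1=\eta$, $dw_2=0$, and fill in the two holes by the first case. Every leaf meets these fillings, so the result is dissipative.
\end{proof}

\begin{rem}
In dimension three, a non-meridional slope on the boundary of a solid torus is filled by spiralling onto a Reeb component, and by Novikov's theorem \cite{Nov} this cannot be avoided in general. In codimension two the leaves can spiral onto the core instead. The core has a loop with holonomy contracting in all transverse directions, and this is what makes the sum possible.
\end{rem}

\section{The case of circle bundles}\label{circle}
Theorem \ref{filling} allows us to fill in the binding of an open book without creating invariant measures.

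\begin{thm}\label{bundles}
Every oriented circle bundle over a closed, oriented 3-manifold carries a smooth foliation by surfaces that has no nonzero invariant transverse measure. In particular, some exact 2-form is positive on its leaves.
\end{thm}
\begin{proof}
Let $E\to M$ be the bundle, and choose an open book on $M$ with connected binding \cite{Mye}. Let $P$ be the page and $\phi$ the monodromy, which is the identity near $\partial P$. Over a tubular neighbourhood of the binding, $E$ is $T^2\times D^2$. The bundle is also trivial over $P$. So the rest of $E$, which we call $E_0$, is obtained from $P\times[0,1]\times S^1$ by an identification
\[ (x,1,t)\sim(\phi(x),0,t+f(x)),\qquad f:P\to S^1. \]
Since $\partial P$ is connected, $f$ has degree zero on it. After a homotopy we may thus assume that $f=0$ near $\partial P$.

Let $\rho:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Writing $\theta$ for the coordinate on $[0,1]$, the equations
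\[ d\theta=0,\qquad dt+\rho(\theta)\,df=0 \]
define a foliation of $E_0$. Each leaf covers a page and therefore meets $\partial E_0$, where the induced foliation is the linear one by the circles $\partial P\times pt$. Every diffeomorphism of $T^3$ is isotopic to a linear one, so Theorem \ref{filling} extends the foliation over $T^2\times D^2$. All leaves meet this dissipative piece, and hence the foliation of $E$ is dissipative. The last statement follows from Theorem \ref{sullivan}.
\end{proof}

Bowden's theorem \cite{Bow} states that if a circle bundle over a closed, oriented 3-manifold is symplectic, then its base is aspherical or $S^2\times S^1$. Combining it with Theorem \ref{bundles} separates taut foliations from symplectic forms, even up to finite covers.

\begin{cor}
Let $M$ be an oriented, nontrivial connected sum other than $\R P^3\#\R P^3$. Then every oriented circle bundle over $M$ carries a taut foliation, but none of its finite covers is symplectic.
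\end{cor}
\begin{proof}
A finite cover of the total space is a circle bundle over a finite cover $M'$ of $M$. We have $\pi_2(M')=\pi_2(M)\neq0$. Moreover $M'\neq S^2\times S^1$, since the only oriented 3-manifolds finitely covered by $S^2\times S^1$ are itself and $\R P^3\#\R P^3$.
\end{proof}

\section{Compact leaves of non-minimal genus}\label{leaves}
We now perform surgery on tori in a product of surfaces. These tori are familiar from the construction of exotic 4-manifolds by Luttinger surgery (cf. \cite{FPS}), but we shall use surgeries of multiplicity zero.

Write $\Sigma=\Sigma_g$ and let $H_1,\dots,H_g\subset\Sigma$ be disjoint one-holed tori, which we call handles. In each $H_i$ choose simple closed curves $a_i,b_i$ that meet transversely in one point. Let $B$ be another closed, oriented surface. We call a finite family of tori $\alpha_n\times\beta_n\subset\Sigma\times B$ \emph{admissible} if
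\begin{enumerate}
\item each $\alpha_n$ is one of the curves $a_i,b_i$, and each $\beta_n$ is a simple closed curve in $B$;
\item $\beta_n\cap\beta_{n'}=\emptyset$ whenever $n\neq n'$ and $\alpha_n,\alpha_{n'}$ lie in the same handle.
\end{enumerate}
Such tori are pairwise disjoint. To \emph{kill} $\alpha_n$ means to remove a tubular neighbourhood of $\alpha_n\times\beta_n$, and to glue in $T^2\times D^2$ so that $\partial D^2$ is attached to a push-off $\alpha_n\times pt$ in the product framing. Killing $\beta_n$ is defined in the same way.

\begin{prop}\label{surgery}
Let $X$ be obtained from $\Sigma\times B$ by killing either $\alpha_n$ or $\beta_n$ on each torus of an admissible family, and let $q\in B\setminus\bigcup\beta_n$. Then $X$ has a taut foliation with $\Sigma\times q$ as a leaf.
\end{prop}
\begin{proof}
We first perturb the horizontal foliation so that the tori become transverse to it. Choose coordinates $(s,x)$ near $\alpha_n=\{x=0\}$, with $s\in\R/\Z$. Let $\eta_n$ be a closed 1-form on $\Sigma$ that is supported in the interior of the handle containing $\alpha_n$ and equals $ds$ near $\alpha_n$.

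Choose an annulus $U_n=\R/\Z\times[-1,1]$ around $\beta_n=\{y=0\}$, with coordinates $(\theta,y)$. We take these annuli to miss $q$, and to be disjoint when they belong to the same handle. Let $Z_n$ be the vector field on $B$ that equals $h(y)\partial_y$ on $U_n$ and vanishes elsewhere. Here $h$ is positive on $(-1,1)$, equals $1$ near $0$, and vanishes to infinite order at $\pm1$. Consider the plane field on $\Sigma\times B$ consisting of the vectors
\[ \xi+\sum_n\eta_n(\xi)Z_n,\qquad \xi\in T\Sigma. \]
This is a connection with curvature $\sum_{n<n'}\eta_n\wedge\eta_{n'}\,[Z_n,Z_{n'}]$. In each term either the forms or the vector fields have disjoint supports. So the plane field is tangent to a foliation $\F_0$.

Let $K\subset B$ be the common zero set of the $Z_n$. It contains $q$, and $\Sigma\times p$ is a leaf for each $p\in K$. We claim that every other leaf meets one of the tori. Fix a point $x_0\in\Sigma$ outside the handles. Such a leaf contains a point $(x_0,p)$ with $p$ in the interior of some $U_n$. Join $x_0$ to $\alpha_n$ by a path that enters no other handle. Along its lift the second coordinate stays in the interior of $U_n$. Travelling around $\alpha_n$ then moves this coordinate by the flow of $Z_n$, which carries it to $\beta_n$ in forward or backward time. This proves the claim.

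Near $\alpha_n\times\beta_n$ the foliation $\F_0$ is spanned by $\partial_x$ and $\partial_s+\partial_y$. In the coordinates $(s-y,\theta;x,y)$, the small tubular neighbourhood $x^2+y^2\leq\varepsilon^2$ is therefore $T^2\times D^2$ foliated by discs. In particular the induced foliation of its boundary is linear. Remove these neighbourhoods, carry out the surgeries, and extend $\F_0$ over the new copies of $T^2\times D^2$ by Theorem \ref{filling}.

Every leaf of the resulting foliation either meets a dissipative piece or lies in $\Sigma\times K$. Hence a nonzero invariant measure is given by a nonzero finite measure $\nu$ on $K$. The closed surface $x_0\times B$ is disjoint from the surgeries, and its intersection number with the class of this measure is $\nu(K)>0$. So the foliation is taut by Theorem \ref{sullivan}.
\end{proof}

We now come to the counterexamples on products.

\begin{thm}\label{products}
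For all $g>k\geq 0$ there is a smooth taut foliation of $\Sigma_k\times T^2$ with a compact leaf of genus $g$ that is homologous to $\Sigma_k\times pt$.
\end{thm}
\begin{proof}
Let $B=\R/\Z\times S^1$, with the curves $c=\{\frac13\}\times S^1$ and $c'=\{\frac23\}\times S^1$. For $k<i\leq g$, kill $a_i$ on the torus $a_i\times c$ and kill $b_i$ on the torus $b_i\times c'$. This family is admissible, so by Proposition \ref{surgery} the resulting manifold $X$ has a taut foliation with the leaf $L=\Sigma\times q$, where $q=(\frac12,pt)$.

It remains to identify $X$. We have $X=M\times S^1$, where $M$ is obtained from $\Sigma\times\R/\Z$ by Dehn surgery on the curves $a_i\times\frac13$ and $b_i\times\frac23$, with the framings given by the level surfaces. Each of these two level surfaces is capped off by meridian discs of the new solid tori to give a surface of genus $k$. The discs divide each solid torus into two 2-handles.

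Thus the two capped surfaces cut $M$ into two pieces. Each piece is obtained from $\Sigma\times I$ by attaching 2-handles along the curves $a_i$ at one end and along the curves $b_i$ at the other, for $i>k$. Since $a_i$ and $b_i$ meet once, $H_i\times I$ together with its two 2-handles is a ball, which we identify with $D^2\times I$ relative to $\partial H_i\times I$. Hence both pieces are products $\Sigma_k\times I$.

It follows that $M$ is a $\Sigma_k$-bundle over the circle whose monodromy is supported in a union of disjoint discs, and so is isotopic to the identity. Therefore $X\cong\Sigma_k\times T^2$. Finally, $L$ separates the two ends of one of the pieces, so it is homologous to $\Sigma_k\times pt$.
\end{proof}

\begin{cor}
Conjecture \ref{conj} is false for $T^4$, and for $\Sigma_k\times T^2$ for every $k\geq1$. On each of these manifolds the two sides of the inequality can differ by an arbitrarily large amount for one fixed surface $S$.
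\end{cor}
\begin{proof}
Take $S=\Sigma_k\times pt$, which is homologous to the leaf $L$. Then $\chi(S)+S\cdot S=2-2k$, whereas $e(T\F)\cdot S+e(N\F)\cdot S=\chi(L)+L\cdot L=2-2g$.
\end{proof}

\section{The simply connected case}\label{sc}
When both factors have genus at least two, there are enough admissible tori to kill the whole fundamental group.

\begin{thm}\label{simply}
For every $g\geq 2$ there is a closed, simply connected 4-manifold $X_g$ with a smooth taut foliation that has a compact leaf of genus $g$ homologous to an embedded sphere. The manifold $X_2$ is homeomorphic to $S^2\times S^2$.
\end{thm}
\begin{proof}
Let $B=\Sigma_2$. Choose standard curves $c_1,d_1,c_2,d_2$ on $B$, so that $c_j$ meets $d_j$ once and there are no other intersections, and let $c_j',d_j'$ be parallel copies. Define $X_g$ by surgery on the following admissible family, where in each torus we kill the underlined curve:
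\[
\begin{array}{lllll}
H_1: & \underline{a_1}\times c_1, & b_1\times\underline{c_1'}, & a_1\times\underline{c_2}, & \underline{b_1}\times c_2',\\[4pt]
H_2: & \underline{a_2}\times d_1, & b_2\times\underline{d_1'}, & a_2\times\underline{d_2}, & \underline{b_2}\times d_2',\\[4pt]
H_i,\ i\geq3: & \underline{a_i}\times c_1, & \underline{b_i}\times c_1'. & &
\end{array}
\]
Choose $q\in B$ off all these curves and outside the thin annuli between parallel copies. By Proposition \ref{surgery}, $X_g$ has a taut foliation with the leaf $L=\Sigma\times q$.

We first show that $X_g$ is simply connected. Let $X^0$ be the complement of the tori in $\Sigma\times B$. Then $\pi_1(X_g)$ is the quotient of $\pi_1(X^0)$ by the killed curves, and $\pi_1(\Sigma\times B)$ is its quotient by the meridians of the tori.

The set $\Sigma^0=\Sigma\setminus\bigcup(a_i\cup b_i)$ is connected, and $\Sigma^0\times B\subset X^0$. A parallel copy of each of $c_1,d_1,c_2,d_2$ is killed. Hence for any $x\in\Sigma^0$ and any curve $\beta$ isotopic to one of these four, the loop $x\times\beta$ is null-homotopic in $X_g$.

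Now let $\alpha\times\beta$ be one of the tori, with $\alpha\subset H_i$. Let $\alpha^*$ be a disjoint parallel copy of the other one of $a_i,b_i$. Let $\beta^*=d_j$ if $\beta\in\{c_j,c_j'\}$, and $\beta^*=c_j$ if $\beta\in\{d_j,d_j'\}$. From the table, $\alpha^*\times\beta^*$ meets $\alpha\times\beta$ transversely in one point and misses all the other tori. So the meridian of $\alpha\times\beta$ bounds a punctured torus in $X^0$. It is thus a commutator of two loops, one of which has the form $x\times\beta^*$ with $x\in\Sigma^0$. Hence all meridians are trivial in $\pi_1(X_g)$.

It follows that $\pi_1(X_g)$ is the quotient of $\pi_1(\Sigma\times B)$ by the killed curves. These include conjugates of all the standard generators, so $\pi_1(X_g)=1$.

Next we compress $L$. For $i\neq2$, join $q$ to $c_1$ by an arc $\delta_i$ whose interior misses the curves $c_j,c_j'$. For $i=2$, join $q$ to $d_1$ by an arc $\delta_2$ whose interior misses the curves $d_j,d_j'$. The annulus $a_i\times\delta_i$ runs from $L$ to the neighbourhood of the torus on which $a_i$ is killed, and it misses the other tori. We cap it off by a meridian disc in the new copy of $T^2\times D^2$.

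This gives $g$ disjoint discs that meet $L$ exactly in their boundaries $a_i\times q$. Moving $a_i$ through parallel curves in $\Sigma$ thickens each disc to an embedded $D^2\times I$ that meets $L$ in $\partial D^2\times I$. Compressing $L$ along these gives an embedded sphere homologous to $L$.

Finally, surgery on tori preserves the Euler characteristic, so $b_2(X_g)=4g-6$. The surfaces $L$ and $x\times B$, for $x\in\Sigma^0$, have square zero and meet once. For $g=2$ they therefore form a basis of $H_2(X_2)$, and $X_2$ is homeomorphic to $S^2\times S^2$ by Freedman's theorem \cite{Fre}.
\end{proof}

Adding a trivial handle to the sphere gives a torus homologous to $L$. So Conjecture \ref{conj} fails on each $X_g$.

\begin{rem}
We have not determined whether $X_2$ is diffeomorphic to $S^2\times S^2$. Our methods also leave open whether every oriented plane field on a closed 4-manifold is homotopic to a taut foliation.
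\end{rem}

\end{document}
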